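# Gaussian fluctuations for a random potential in dimension four, up to the critical coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem for the Green's function of $1-\Delta$ perturbed by a rapidly oscillating random potential on the four-dimensional torus. For mollified white noise with coupling $\hat\lambda|\log\varepsilon|^{-1/2}$, it holds for every $\hat\lambda<\sqrt2\,\pi$. It was previously known for small $\hat\lambda$. We also treat non-Gaussian potentials, and show that in the Gaussian case the operator loses positivity at the smaller value $\hat\lambda=2\pi/\sqrt3$.

## 1. Background and results

Let $P$ be an elliptic operator with inverse $G$, and let $q$ be a centered mixing random field. Extending [2], Bal [1] proved for $d\le3$ that the solution of $Pu_\varepsilon+q(x/\varepsilon)u_\varepsilon=f$ satisfies
$$\varepsilon^{-d/2}\langle u_\varepsilon-Gf,f'\rangle\Longrightarrow-\sigma\int Gf\,Gf'\,dW .$$
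In [1, §2.4] he points out two limitations: the proof fails for $d\ge4$, and it does not reach potentials of amplitude close to $\varepsilon^{-d/2}$.

For amplitude one, Jing [3] reached $d\le5$, and Biskup, Fukushima and König [4] treated lattice eigenvalues in all dimensions. Gu and Bal [5] treated parabolic equations with amplitude $\varepsilon^{-1}$. In $d=4$ the strongest results concern mollified white noise with coupling $\hat\lambda|\log\varepsilon|^{-1/2}$.

* Gabriel and Rosati [6] proved that each fixed term of the renormalized perturbation series has a Gaussian limit. These limits are summable for $\hat\lambda<\sqrt2\pi$, giving the variance $2\pi^2/(2\pi^2-\hat\lambda^2)$.
* Deng and Shen [7] proved the limit theorem for the Green's function itself when $\hat\lambda$ is sufficiently small. They leave the range $\hat\lambda<\sqrt2\pi$ open [7, §1.2.1].

**Setting.** Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^4$, $P=1-\Delta$ and $G=P^{-1}$. On $\varepsilon^{-1}\mathbb T$ let
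$$q=q_b+a\,\rho*\xi,\qquad a\ge0 .$$
Here $\xi$ is white noise, and $\rho\in C_c^\infty$ is a probability density invariant under the symmetries of the cube. The field $q_b$ is continuous, centered and independent of $\xi$. It is bounded and has finite range of dependence, uniformly in $\varepsilon$. Its law is invariant under translations and the symmetries of the cube. Normalize $\int\mathbb E\,q(0)q(x)\,dx=1$, and fix $K\ge1$ such that
$$\mathbb E\,e^{\langle\phi,q\rangle}\le e^{K\|\phi\|_2^2/2}\quad\text{for all }\phi. \tag{1}$$
Such a $K$ exists by Hoeffding's lemma and finite range. In the *Gaussian case* $q=\rho*\xi$, we take $K=1$.

Let $\lambda=\lambda_\varepsilon\to0$ satisfy $\lambda\ge\varepsilon^2$ and $\lambda^2|\log\varepsilon|\to2\pi^2\theta$, where $\theta\ge0$. Put
$$H_\varepsilon=P+\lambda\varepsilon^{-2}q(\cdot/\varepsilon)+c_\varepsilon .$$
Bal's scaling is $\lambda=\varepsilon^2$. The scaling of [6, 7] has $\theta=\hat\lambda^2/2\pi^2$. We write "w.h.p." for "with probability tending to one as $\varepsilon\to0$".

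**Theorem 1.** *Suppose that $K\theta<2/3$, or that $a>0$ and $K\theta<1$. There are constants $c_\varepsilon=O(\lambda^2\varepsilon^{-2})$ such that $H_\varepsilon$ is invertible w.h.p. and*
$$\lambda^{-1}\langle f',(H_\varepsilon^{-1}-G)f\rangle\Longrightarrow-\frac1{\sqrt{1-\theta}}\int_{\mathbb T}Gf\,Gf'\,dW$$
*jointly for trigonometric polynomials $f,f'$, where $dW$ is white noise. If $a>0$, the kernels converge in law in $H^{-s_*}(\mathbb T\times\mathbb T)$ for a fixed large $s_*$.*

**Theorem 2.** *Take these $c_\varepsilon$. If $K\theta<2/3$, then $H_\varepsilon>0$ w.h.p. In the Gaussian case with $2/3<\theta<1$, there is $c>0$ such that $\inf\operatorname{spec}H_\varepsilon\le-c\varepsilon^{-2}$ w.h.p.*

In the Gaussian case Theorem 1 covers all $\hat\lambda<\sqrt2\pi$, up to the point where the variance diverges. This answers the question of Deng and Shen. The non-Gaussian result for $\theta>0$ and the threshold $2/3$ are also new. Our counterterm is defined implicitly, and we make no claim for $\theta\ge1$.

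**Method.** We use a Wilsonian renormalization group in the spirit of Gawędzki–Kupiainen and of [8, 9], and tune the mass by the nested intervals of Bleher and Sinai. At each scale we erase the effective potential wherever it comes close to creating a bound state. A large deviation bound with the sharp Sobolev constant shows that far fewer than $r^{-4/3}$ places are erased at scale $r$. We then restore the erased parts by spectral averaging along a Cameron–Martin shift concentrated at these places. The exponent $4/3$ is exactly what this last step needs.

We use three published results.

* **Sobolev inequality** [10]. On $\mathbb R^4$, $\|\nabla f\|_2^2\ge S\|f\|_4^2$ with $S^2=32\pi^2/3$.
* **Cumulant bound** [11, Ch. 9]. Consider $n$ random variables bounded by $b$, with a dependency graph of degree less than $D$. The $l$-th cumulant of their sum is at most $n(2D)^{l-1}l^{l-2}b^l$ in absolute value.
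* **Boole's inequality** [12]. For a finite signed atomic measure $\mu$ on $\mathbb R$, the set of $t$ with $|\int(x+t)^{-1}d\mu(x)|>y$ has measure at most $C\|\mu\|/y$.

## 2. Conventions

Fix $\delta>0$ with $13\delta<1/K-\theta$. If $K\theta<2/3$, require also $13\delta<1/K-3\theta/2$. Set
$$N=\lambda^{-2},\qquad m=(\log N)^2,\qquad \Lambda=e^{(\log N)^{1/4}},\qquad R=e^{(\log N)^{1/2}} .$$
For each fixed $C$ we have $m^C\ll\Lambda$, $\Lambda^C\ll R$ and $R^C\ll N$. A quantity is *negligible* if it is $O(N^{-n})$ for every $n$. An example is $R^Ce^{-cm}$.

Let $r_j=\varepsilon R^j$, and let $J$ be the last index with $r_J\le N^{-1/100}$. Then $J\le CN/\log R$. Constants and $o(1)$ terms are uniform in $j\le J$, and $\varepsilon$ is always small.

In *$j$-units* the unit of length is $r_j$, and potentials and Schrödinger operators are multiplied by $r_j^2$. Thus $P=r_j^2-\Delta$. The $L^2$ norm of a potential does not depend on the unit. We identify convolution operators with their kernels.

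An *operator of level $j$* is a real symmetric operator which, in $j$-units, has the form
$$Uf(x)=\int u(x,y)f(x+y)\,\nu_j(dy),\qquad \nu_0=\text{Dirac mass at }0,\quad \nu_j(dy)=e^{-|y|/m}dy\ \ (j\ge1).$$
We put $|U|(x)=\sup_y|u(x,y)|$ and rescale this function as a potential. Hölder's inequality gives
$$|\langle f,Uf'\rangle|\le Cm^4\,\||U|\|_{L^2(\operatorname{supp}f)}\|f\|_4\|f'\|_4 . \tag{2}$$
For a ball $B$, define the unit-independent quantity
$$\beta_U(B)=\sup\{|\langle f,Uf\rangle|:f\in H_0^1(B),\ \|\nabla f\|_2\le1\}.$$

## 3. One renormalization step

This section is deterministic. Let $U$ have level $j$, with $|U|\le m$ in $j$-units. We work in $(j+1)$-units.

Fix a smooth radial probability density $\kappa$ supported in $B(0,1/2)$. Let $k$ be the multiple of $\kappa$ with $\int k(x)e^{r_{j+1}x_1}dx=1$. Then $1-Cr_{j+1}^2\le\int k\le1$. Write $k_x=k(\cdot-x)$, and set
$$\Gamma=(1-k^2)G,\qquad \|f\|_\Gamma^2=\langle f,\Gamma^{-1}f\rangle .$$
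By the mean value property for $P$, the kernel $\Gamma$ is supported in the unit ball. It satisfies $|\Gamma|\le C|x|^{-2}$ and $|\nabla\Gamma|\le C|x|^{-3}$. Its symbol shows that $\|f\|_\Gamma^2\ge\langle f,Pf\rangle$ and $\|f\|_\Gamma\asymp\|f\|_{H^1}$.

Let $b_1$ increase linearly from $0$ to $1$ on $[1-3\delta,1-2\delta]$. Let $b_2$ decrease linearly from $1$ to $0$ on $[1,2]$. Extend both by constants, and define the erasing function
$$\chi(y)=1-\sup_x\,b_1\big(\beta_U(B(x,m^4))\big)\,b_2(|x-y|/m^4).$$
Given a number $s$ with $|s|\le1/2$, the step $U\mapsto U'$ is
$$\hat U=\chi U\chi,\qquad Q=(1+\Gamma\hat U)^{-1},\qquad U^\flat=k\hat UQk,$$
$$Z=1+sk^2,\qquad P+U'=Z(P+U^\flat)Z. \tag{3}$$

**Lemma 3.** *Let $0\le\omega\le\chi$ be $2m^{-4}$-Lipschitz. Put $U_\omega=\omega U\omega$ and $Q_\omega=(1+\Gamma U_\omega)^{-1}$.*

*(a) $|\langle f,U_\omega f\rangle|\le(1-\delta)\|f\|_\Gamma^2$. Hence $Q_\omega$ exists and $\|Q_\omega\Gamma F\|_\Gamma\le C\|F\|_{4/3}$.*

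*(b) $\|e^{c\phi}Q_\omega e^{-c\phi}\|_{L^2\to L^2}\le R^C$ for every $1$-Lipschitz $\phi$.*

*(c) $|U^\flat(x,y)|\le\min(C,R^Ce^{-c|x-y|})$. Hence, at level $j+1$, $|U'|\le C$ and $|U'-U^\flat|\le C|s|$.*

*Proof.* (a) We use IMS localization. Let $\vartheta_x$ be the translates of an $L^2$-normalized smooth bump at scale $m^4$, supported in $B(x,m^4)$. Then
$$\Big|1-\int\vartheta_x(y)\vartheta_x(z)\,dx\Big|\le Cm^{-8}|y-z|^2 .$$
Schur's test gives $\|U-\int\vartheta_xU\vartheta_x\,dx\|\le Cm^{-8}\cdot m\cdot m^6$. Also $\omega\vartheta_x=0$ unless $\beta_U(B(x,m^4))\le1-2\delta$. Therefore
$$|\langle f,U_\omega f\rangle|\le(1-2\delta)\int\|\nabla(\vartheta_x\omega f)\|_2^2\,dx+\tfrac Cm\|f\|_2^2\le(1-2\delta+o(1))\|f\|_\Gamma^2 .$$

(b) Split the kernel of $U_\omega$ at distance $1$ into a near part $U^{\rm n}$ and a far part. The far part has negligible norm, even after conjugation by $e^{c\phi}$. By (a), $(\Gamma U^{\rm n})^n$ has norm at most $R^C(1-\delta/2)^n$. Its range is at most $2n$, so conjugation costs a factor at most $Cn^Ce^{2cn}$. For small $c$ the Neumann series converges in the conjugated norm. A second Neumann series adds the far part.

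(c) We have $U^\flat(x,y)=\langle k_x,\hat UQk_y\rangle$. By (a) this is at most $\delta^{-1}\|k\|_\Gamma^2$ in absolute value. Part (b) gives the decay. ∎

In $0$-units put $U_0=T(\lambda q)+c_0$, where $T$ truncates at $\pm m/2$ and $c_0=\varepsilon^2c_\varepsilon$ satisfies $|c_0|\le1$. Given numbers $s_j$, put $U_{j+1}=U_j'$ and $H_j=P+U_j$. By (c), the iteration is defined for every realization of $q$. Gaussian tails give $H_0=H_\varepsilon$ w.h.p.

**Lemma 4 (locality).** *In $j$-units, changing $q$ outside $B(x,\ell)$, where $\ell\ge m^5$, changes $u_j(x,\cdot)$ by at most $e^{-\ell/m}$ in the supremum norm.*

*Proof.* This is clear for $j=0$. Assume it for $j$, use $(j+1)$-units, and mark the changed objects by $\circ$. On $B(x,\ell/2)$ we have $|U_j-U_j^\circ|\le R^2e^{-R\ell/2m}$. By (2), $\beta$ and hence $\chi$ depend on $U$ in a Lipschitz way. So $\hat U-\hat U^\circ$, compressed to $B(x,\ell/4)$, has norm at most $R^Ce^{-R\ell/2m}$. Now
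$$\hat UQ-\hat U^\circ Q^\circ=Q^*(\hat U-\hat U^\circ)Q^\circ .$$
By Lemma 3(b), the new kernels differ by at most $R^Ce^{-c\ell}$ on $B(x,\ell/8)^2$. For more distant second arguments use Lemma 3(c). Finally, $R^Ce^{-c\ell}\le e^{-\ell/m}$. ∎

The next lemma shows that $U'$ is controlled by a local average of $U$. Let $\kappa'=R^2\kappa(\sqrt R\,\cdot)$, and define
$$h=\kappa'*(U1),\qquad \mathfrak h(x)=\|h\|_{L^2(B(x,3R^2))},\qquad \mathfrak u(x)=\||U|\|_{L^2(B(x,4R^2))}.$$

**Lemma 5.** *The following hold at each $x$, up to an additive error $R^C|s|$ and a negligible error.*

*(a) $|U'-kUk|\le m^C\mathfrak u^2$.*

*(b) $|U'|\le C\mathfrak h+CR^{-c}\mathfrak u$.*

*(c) If $\mathfrak h\le(1-4\delta)S$ and $\mathfrak u\le\Lambda^2$, then $\beta_{U'}(B(x,R^2))\le1-4\delta+o(1)$.*

*Proof.* By Lemma 3(c), it suffices to estimate $\langle\varphi,\hat UQ\varphi'\rangle$ in two cases:

* $\varphi=k_x$ and $\varphi'=k_y$, with $|x-y|\le m$;
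* $\varphi=\varphi'=kf$, with $f\in H^1_0(B(x,R^2))$ and $\|\nabla f\|_2=1$.

Let $\omega$ be $\chi$ times a cutoff equal to $1$ on $B(x,2R^2)$ and supported in $B(x,3R^2)$. By Lemma 3(b) and the resolvent identity above, we may replace $\hat UQ$ by $U_\omega Q_\omega$ with negligible error. All functions below are then supported in a Euclidean ball.

For (a), inequality (2) and Lemma 3(a) give $|\langle k_x,U_\omega Q_\omega\Gamma U_\omega k_y\rangle|\le m^C\mathfrak u^2$. The remaining term $\langle k_x,(U_\omega-U)k_y\rangle$ is bounded by $m^C\mathfrak u$. It vanishes unless erasing occurs nearby, which by (2) forces $\mathfrak u\ge m^{-5}$.

Since $|U'|\le C$, in (b) and (c) we may assume $\mathfrak h\le(1-4\delta)S$ and $\mathfrak u\le R^c$, with $c$ small. Put $V=\kappa'*(U_\omega1)$. Since $\omega$ is Lipschitz, $\|V-\omega^2h\|_2\le m^CR^{-1/2}\mathfrak u$. Thus
$$\|V\|_2\le\mathfrak h+m^CR^{-1/2}\mathfrak u\le(1-3\delta)S. \tag{4}$$
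With $F=Q_\omega\varphi$ and $F'=(1+\Gamma V)^{-1}\varphi'$, we have
$$\langle\varphi,U_\omega Q_\omega\varphi'\rangle-\langle\varphi,V(1+\Gamma V)^{-1}\varphi'\rangle=\langle F,(U_\omega-V)F'\rangle. \tag{5}$$
Since $F=\varphi-Q_\omega\Gamma U_\omega\varphi$, Lemma 3(a) gives $\|F\|_4+\|\nabla F\|_2\le m^C(1+\mathfrak u)$.

For $F'$ we gain integrability by Meyers' interpolation argument. By the Sobolev inequality, $\Gamma V$ has norm at most $1-3\delta$ on $L^4(\mathbb R^4)$. By Hardy–Littlewood–Sobolev, it has bounded norm on $L^8$. So it has norm at most $1-\delta$ on $L^p$ for some $p=p(\delta)>4$. Put
$$1/p_1=1/4+1/p,\qquad 1/p_2=1/2+1/p,\qquad \sigma=1-4/p.$$
Then $\|F'\|_p\le C$, and $F'=\varphi'-\Gamma VF'$ gives $\|\nabla F'\|_{p_1}\le C$. Consequently $\|FF'\|_{p_1}+\|\nabla(FF')\|_{p_2}\le m^C(1+\mathfrak u)$. Interpolation yields
$$\|F'(\cdot+y)-F'\|_4\le C|y|^\sigma,\qquad \|(FF')(\cdot+y)-FF'\|_2\le m^C(1+\mathfrak u)|y|^\sigma .$$
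The right side of (5) equals
$$\langle F,U_\omega F'-(U_\omega1)F'\rangle+\langle U_\omega1,FF'-\kappa'*(FF')\rangle .$$
It is therefore bounded by $m^CR^{-\sigma/2}\mathfrak u(1+\mathfrak u)\le R^{-c}\mathfrak u$, with $c=\sigma/5$.

Part (b) now follows from $|\langle k_x,V(1+\Gamma V)^{-1}k_y\rangle|\le C\|V\|_2$. For (c), use
$$\langle kf,V(1+\Gamma V)^{-1}kf\rangle=\min_w\big\{\langle kf+w,V(kf+w)\rangle+\|w\|_\Gamma^2\big\}. \tag{6}$$
Cauchy–Schwarz in Fourier variables gives $\|\nabla(kf+w)\|_2^2\le\langle f,Pf\rangle+\|w\|_\Gamma^2$. So (6) is at least $-S^{-1}\|V\|_2\langle f,Pf\rangle$. Taking $w=0$ shows that it is at most $S^{-1}\|V\|_2\langle f,Pf\rangle$. Since $\langle f,Pf\rangle=1+o(1)$, (4) finishes the proof. ∎

Write $\mathfrak h_{j+1},\mathfrak u_{j+1}$ for these quantities when $U=U_j$. In $0$-units, put $\mathfrak h_0(x)=\|U_0\|_{L^2(B(x,3R^2))}$ and $\mathfrak u_0=0$. Conclusion (c) then also holds for $U_0$, by the Sobolev inequality.

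## 4. The flow

Write $\xi=\sqrt{1-N^{-2}}\,\tilde\xi+N^{-1}\xi'$ with independent white noises $\tilde\xi,\xi'$. A tilde marks objects built from $\tilde q=q_b+a\rho*\tilde\xi$. The pair $(q,\tilde q)$ is exchangeable. Define
$$M_j=\mathbb EU_j,\qquad X_j=U_j-M_j,\qquad v_j=X_j1,\qquad \Sigma_j=M_j-\mathbb E[X_jGX_j],$$
$$g_j=\int\mathbb E\,v_j(0)v_j(x)\,dx,\qquad \tilde g_j=\int\mathbb E\,v_j(0)\tilde v_j(x)\,dx,\qquad g_j^*=\max(g_j,K\lambda^2).$$
The operators $M_j$ and $\Sigma_j$ are convolutions with cubic symmetry. In $j$-units put
$$\mu_j=\int\Sigma_j(dx),\qquad s_j=\frac1{16}\int|x|^2\,\Sigma_j(dx).$$
This specifies the numbers $s_j$ in (3).

For a stationary random operator $Y$, let
$$[Y]_p=\int(1+|y|)^4\,\|Y(x,x+dy)\|_{L^p(\Omega)} .$$
A Dirac mass at $y=0$ is allowed, and we omit $p$ for deterministic $Y$. We have $[YY']_p\le[Y]_{2p}[Y']_{2p}$. Write $Y=\mathcal O(t)$ if $[Y]_p\le C_pR^Ct$ for all finite $p$. Finally set
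$$\eta_j=\lambda^2R^{-j}+\lambda^{7/2},\qquad d_j=\lambda^3R^{-j}+\lambda^4 .$$

**Proposition 6.** *There is $c_0=O(\lambda^2)$ such that for all $j\le J$, in $j$-units,*
$$\mathbb E\exp\big(N|U_j|(x)^2/\Lambda^2\big)\le2,\qquad |\mu_j|\le\eta_j,\qquad[\Sigma_j]\le R\eta_j . \tag{7}$$
*Moreover, for $R^{-2}\le t\le m$ and each fixed $b$,*
$$g_j,\ \tilde g_j=\frac{1+o(1)}{N-\frac1{2\pi^2}\log(r_j/\varepsilon)}, \tag{8}$$
$$\mathbb P(\mathfrak h_j(x)>t)\le e^{-(1-o(1))t^2/(2g_j^*)},\qquad \mathbb P(|\mathfrak h_j(x)-\tilde{\mathfrak h}_j(x)|>\delta)\le e^{-bN}. \tag{9}$$

*Proof.* We first explain how locality is used. Setting $q=0$ outside $B(x,m^5)$ replaces $u_j(x,\cdot)$ by a field with range of dependence $3m^5$. The error is deterministic and negligible. All exponential estimates below involve volumes and coefficients at most $N^C$, so this replacement is harmless in them. Beyond this range, Lemma 4 gives exponential decay of covariances and higher cumulants, so their integrated tails are negligible.

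Suppose a field $Y$ has range $m^C$, and $\log\mathbb Ee^{tY(x)}\le bt^2$ for all $x$ and $|t|\le t_0$. Then
$$\log\mathbb Ee^{\langle\phi,Y\rangle}\le m^Cb\|\phi\|_2^2\quad\text{whenever }m^C\|\phi\|_\infty\le t_0 . \tag{10}$$
To see this, colour cubes of side about one with $m^C$ colours, so that cubes of one colour are independent. Apply Hölder's inequality between colours and Jensen's inequality within each cube.

The induction hypothesis is that, for $c_0$ in a closed interval $I_j$, (7) holds at all levels up to $j$, and $\mu_j(I_j)=[-\eta_j,\eta_j]$.

For $j=0$, $\mu_0-c_0$ is a constant of size $O(\lambda^2)$. This defines $I_0$, on which $[\Sigma_0]\le C\lambda^2$. The first bound in (7) is immediate, as is (8). Gaussian concentration gives (9), since $\|\rho*\xi\|_{L^2(B)}$ is a $1$-Lipschitz function of $\xi$.

Assume the hypothesis for some $j<J$. It gives, in $j$-units,
$$[U_j]_p\le C_pm^C\Lambda\lambda,\qquad[M_j]\le3R\lambda^2,\qquad|s_j|\le R\eta_j,\qquad\sum_{i\le j}|s_i|\le CR\lambda^{3/2}. \tag{11}$$
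The colouring argument also gives
$$\mathbb E\exp\big(N\mathfrak u_{j+1}(x)^2/\Lambda^3\big)\le e^{R^C}. \tag{12}$$

**Step 1: expansion and third moments.** With $U=U_j$, we claim that
$$U_{j+1}=k(U-U\Gamma U+U\Gamma U\Gamma U)k+(Z^2-1)P+\mathcal O(d_j). \tag{13}$$
By (2) and (12), $\mathbb P(\chi(x)\ne1)\le e^{-\sqrt N}$, so $\hat U-U=\mathcal O(\lambda^4)$. The remainder in the expansion of $U^\flat$ has kernel $-\langle F_x,Qk_y\rangle$, where $F_x=(\hat U\Gamma)^3\hat Uk_x$. Hölder's inequality gives
$$\|F_x(z)\|_{L^p(\Omega)}\le C_pR^C\lambda^4e^{-|z-x|}.$$
By Lemma 3(b), the remainder is $\mathcal O(\lambda^4)$. Finally $ZU^\flat Z-U^\flat=\mathcal O(\lambda\eta_j)$. This proves (13).

Let $\tau_j$ be the supremum of $|\mathbb E\,Y_1Y_2Y_3|$, where each $Y_i$ is a value of $u_j-\mathbb Eu_j$ or of its tilde version. Such a moment is negligible unless the three base points lie within distance $m^C$ in $j$-units. So the corresponding moments for $kX_jk$ are at most $m^CR^6R^{-8}\tau_j$, up to a negligible error. Lemma 5(a) and (12) give
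$$\tau_{j+1}\le m^CR^{-2}\tau_j+R^C\lambda^4 .$$
Since $\tau_0\le C\lambda^3$, there is a fixed integer $n\ge1$ with
$$\tau_i\le R^nd_i\qquad(i\le j+1). \tag{14}$$

**Step 2: the mean.** By (11), (13) and (14),
$$M_{j+1}=k^2\big(M_j-\mathbb E[X_j\Gamma X_j]\big)+2s_jk^2P+\mathcal O(d_j),$$
$$\mathbb E[X_{j+1}GX_{j+1}]=k^2\,\mathbb E[X_jk^2GX_j]+\mathcal O(d_j).$$
In the second line, locality lets us cut off $G$ at distance $R^C$. Since $\Gamma+k^2G=G$,
$$\Sigma_{j+1}=k^2\Sigma_j+2s_jk^2P+\mathcal O(d_j).$$
Taylor's formula and cubic symmetry give, in $(j+1)$-units,
$$\big[k^2\Sigma_j-R^2\mu_jk^2-2s_j\Delta k^2\big]\le CR^{-2}\cdot R\eta_j .$$
The Laplacian terms cancel, and therefore
$$\big[\Sigma_{j+1}-R^2\mu_jk^2\big]\le C\eta_{j+1}. \tag{15}$$
In particular $\mu_{j+1}=(1+o(1))R^2\mu_j+O(\eta_{j+1})$. For fixed $\varepsilon$, all our operations are continuous in $c_0$. Hence some closed interval $I_{j+1}\subset I_j$ satisfies $\mu_{j+1}(I_{j+1})=[-\eta_{j+1},\eta_{j+1}]$. On this interval (15) gives $[\Sigma_{j+1}]\le C\eta_{j+1}$. This proves the last two bounds of (7) at level $j+1$.

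**Step 3: the variance.** We show that
$$\tilde g_{j+1}-\tilde g_j=\frac{\log R}{4\pi^2}\,\tilde g_j(\tilde g_j+g_j)+O(g_j^2)+\epsilon_j,\qquad\sum_j|\epsilon_j|=o(\lambda^2). \tag{16}$$
The same proof with $\tilde q=q$ gives the equation for $g_j$. By (13), one step changes either quantity by $O(R^C\lambda^3+R\lambda^2r_{j+1}^2)$. This handles $j<n$.

For $j\ge n$, put $i=j-n$, work in $i$-units, and drop the index $i$ from $U,X,M,v$. For $l\in\{n,n+1\}$, let $\bar k_l$ be the product of the mollifiers of the next $l$ steps, and put $D_l=(1-\bar k_l^2)G$.

As formal power series, the maps $U\mapsto kU(1+(1-k^2)GU)^{-1}k$ compose by multiplying the mollifiers. Iterating (13) therefore gives
$$U_{i+l}=\bar k_l(U-UD_lU+UD_lUD_lU)\bar k_l+\text{deterministic}+\mathcal O(d_i).$$
Write $\bar M=\int M$ and $\bar D_l=\int D_l$. Up to a constant, a factor $1+O(r_{j+1}^2)$, and the contribution of an $\mathcal O(d_i)$ operator, $\langle1,U_{i+l}1\rangle$ equals
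$$(1-2\bar M\bar D_l)\langle1,v\rangle-\langle v,D_lv\rangle+\langle D_lv,XD_lv\rangle .$$

Introduce the even kernels
$$\gamma(x)=\mathbb E\,v(0)v(x),\qquad\tilde\gamma(x)=\mathbb E\,v(0)\tilde v(x),\qquad\gamma'=\mathbb E[X\langle1,\tilde v\rangle].$$
Their integrals are $g_i,\tilde g_i,\tilde g_i$. Each has total variation at most $m^C\Lambda^2\lambda^2$ and negligible tails beyond distance $m^C$.

Take the covariance per unit volume of $\langle1,U_{i+l}1\rangle$ with its tilde version. Splitting fourth moments into pairings and cumulants gives
$$\begin{aligned}\tilde g_{i+l}={}&\tilde g_i+2\int(D_l*\tilde\gamma)^2+2\int(D_l*\gamma)(D_l*\gamma')\\&-4\tilde g_i\bar D_l\Big(\bar M-\int D_l\gamma\Big)+\mathcal K_l+O(R^C\lambda d_i+R\lambda^2r_{j+1}^2).\end{aligned} \tag{17}$$
Here $\mathcal K_l$ consists of third cumulants integrated against one factor $D_l$, and fourth cumulants integrated against two.

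The kernel $D_l$ is supported in $|x|\le2R^l$ and bounded by $C|x|^{-2}$. Also
$$|\nabla^b(G-D_l)|\le C(R^l+|x|)^{-2-b}\quad(b=0,1),\qquad G(x)=\frac{1+O(r_i|x|)}{4\pi^2|x|^2}.$$
We use these bounds to compare (17) for $l=n+1$ and $l=n$. Put $D'=D_{n+1}-D_n$.

* We have $\bar M-\int D_l\gamma=\mu_i+\int(G-D_l)\gamma$ and $|\bar D_l|\le CR^{2l}$. So the term containing $\bar M$ is $O(g_i^2+d_i)$.
* Every term of $\mathcal K_{n+1}-\mathcal K_n$ contains a factor $D'$, and $|D'|\le CR^{-2n}$. The cumulant confines all variables to within distance $m^C$. By (14), the difference is at most $m^CR^{-2n}(\tau_i+\Lambda^4\lambda^4)\le d_i$.
* The difference of the second integrals in (17) is
$$\int(D_{n+1}+D_n)\,(D'*\gamma*\gamma')=g_i\tilde g_i\int(D_{n+1}^2-D_n^2)+O(m^C\Lambda^4\lambda^4R^{-n}).$$
The same holds for the first integrals, with $\tilde g_i^2$ in place of $g_i\tilde g_i$.

Finally,
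$$\int(D_{n+1}^2-D_n^2)=\int_{R^n<|x|<R^{n+1}}G(x)^2dx+O(1)=\frac{\log R}{8\pi^2}+O(1).$$
Replacing $g_i,\tilde g_i$ by $g_j,\tilde g_j$, we obtain (16) with $|\epsilon_j|\le C(d_{j-n}+R\lambda^2r_{j+1}^2)$. These errors sum to $o(\lambda^2)$ because $J=o(N)$.

Equation (16) is an Euler scheme for $(Ng_j,N\tilde g_j)$, with step $\log R/(2\pi^2N)$, for the system
$$y'=y^2,\qquad\tilde y'=\tilde y(\tilde y+y)/2,\qquad y(0)=\tilde y(0)=1.$$
The total error is $o(1)$ as long as $Ng_j$ stays bounded. The solution $y=\tilde y=(1-t)^{-1}$ is bounded for $t\le\theta+o(1)$. The discrete Gronwall inequality gives (8) up to level $j+1$.

**Step 4: large deviations.** We rescale test functions like potentials, so that $\langle\phi,v_j\rangle$ is independent of the unit. Call $\phi$ *admissible* if, in $j$-units, it is supported in a ball of radius $R^4$ and
$$\|\phi\|_2\le1,\qquad\|\phi\|_\infty\le C/R,\qquad\|\nabla\phi\|_2\le C.$$
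We claim that for admissible $\phi$ and $|t|\le N\sqrt R$,
$$\mathbb Ee^{t\langle\phi,v_j\rangle}\le2e^{(1+o(1))g_j^*t^2/2},\qquad\mathbb Ee^{t\langle\phi,v_j-\tilde v_j\rangle}\le2e^{o(1)\lambda^2t^2}. \tag{18}$$

Define centered fields $y_l$ by $v_0=\lambda q+y_0$ and $v_{l+1}=(\int k)\,k*v_l+y_{l+1}$, where $k$ is the mollifier of step $l$. In $l$-units,
$$\mathbb E\exp(N|y_l(x)|/\Lambda^4)\le e^{R^C}.$$
For $l\ge1$ this follows from Lemma 5(a) and (12). For $l=0$ use $|T(z)-z|\le z^2$. It implies
$$\log\mathbb Ee^{ty_l(x)}\le R^{C'}\lambda^4t^2\qquad(|t|\le N/\Lambda^4). \tag{19}$$
Indeed, for $|t|\ge N/R^{C+1}$ the bound $R^C$ suffices. For smaller $t$, use Taylor's formula and Jensen's bound $\mathbb E\exp(2N|y_l|/R^{C+1})\le2$.

Let $i=\max(0,j-\lceil2\log N/\log R\rceil)$. Then
$$\langle\phi,v_j\rangle=\langle\phi_i,v_i\rangle+\sum_{i<l\le j}\langle\phi_l,y_l\rangle,$$
where each $\phi_l$ is $\phi$ convolved with a measure of mass at most one. If $i=0$, split off $y_0$ as well. There are $o(m)$ terms containing some $y_l$. Apply Hölder's inequality with exponent $m$ to each of them, and with exponent $1+o(1)$ to the main term. By (10) and (19), the former contribute $R^C\lambda^4t^2=o(\lambda^2t^2)$ to the logarithm.

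If $i=0$, the main term is controlled by (1). If $i>0$, then in $i$-units it is a sum over at most $R^CN^8$ cubes of variables bounded by $m^CN^{-4}$. By the cumulant bound, the cumulants of order at least three contribute at most
$$R^CN^8(|t|m^CN^{-4})^3=o(1).$$
Its variance is
$$g_i\|\phi_i\|_2^2+O(m^C\Lambda^2\lambda^2\|\nabla\phi_i\|_2^2), \tag{20}$$
which is at most $(1+o(1))g_j$.

For $v_j-\tilde v_j$, replace $g_i$ by $2(g_i-\tilde g_i)$, which is $o(\lambda^2)$ by (8). When $i=0$, use instead that $\xi-\tilde\xi$ is $O(1/N)$ times a white noise. This proves (18).

The function $h$ defining $\mathfrak h_{j+1}$ is $R^C$-Lipschitz. In $L^2(B(x,3R^2))$ it is thus within $R^{-3}$ of a fixed space of step functions of dimension $R^C$. Its mean has norm at most $R^C\lambda^2$. Take an $R^{-1}$-net of the unit sphere of that space and convolve its elements with $\kappa'$. This gives $e^{R^C}$ admissible functions such that
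$$\mathfrak h_{j+1}(x)\le(1+o(1))\max_\phi|\langle\phi,v_j\rangle|+CR^{-3}.$$
The same bound holds for $|\mathfrak h_{j+1}-\tilde{\mathfrak h}_{j+1}|$ with $v_j-\tilde v_j$. Chernoff's inequality and (18) give (9) at level $j+1$.

**Step 5: closing the induction.** In $(j+1)$-units, the kernel of $kU_jk$ is
$$\langle k_xk_y,v_j\rangle+\langle k_x,(X_j-v_j)k_y\rangle+(kM_jk)(x,y).$$
Its contribution to $|kU_jk|(x)$ from $|x-y|\ge2$ is negligible. The first term is controlled by (18). The second is sub-Gaussian with norm at most $m^C\Lambda\lambda/R$, by (10) and the smoothness of $k_y$. The third is $O(R^3\lambda^2)$. The same holds for derivatives in $y$. Sobolev embedding in $y$ and Jensen's inequality give
$$\mathbb P(|kU_jk|(x)>t)\le Ce^{-cNt^2}\qquad(t\le1).$$

For $\lambda\le t\le1/R$, (12) gives $\mathbb P(m^C\mathfrak u_{j+1}^2>t)\le e^{-Nt^2}$. Lemma 5(a) then yields
$$\mathbb P(|U_{j+1}|(x)>t)\le Ce^{-cNt^2}.$$
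For $1/R\le t\le C$, this bound follows from Lemma 5(b), (9) and (12). For other $t$ it is trivial, using Lemma 3(c). Since $\Lambda\to\infty$, it implies the first bound of (7) at level $j+1$. Any $c_0\in I_J$ proves the proposition. ∎

## 5. Erased regions and approximate solutions

We return to the original units. Let $\mathcal N_j$ be a maximal $r_j$-separated subset of $\mathbb T$, and put
$$\mathcal B_j=\{z\in\mathcal N_j:\tilde{\mathfrak h}_j(z)>(1-5\delta)S\}.$$
These sets depend only on $\tilde q$, so they are independent of $\xi'$.

**Lemma 7.** *There is $\alpha\in(0,1)$ such that w.h.p., for all $j<J$, every point where $\chi_j\ne1$ is within $r_j$ of $\mathcal B_j$, and*
$$|\mathcal B_j|\le r_j^{-4/3}e^{-\alpha N}. \tag{21}$$
*If $K\theta<2/3$, then w.h.p. all $\mathcal B_j$ are empty.*

*Proof.* The nets have at most $e^{CN}$ points in total. By (9) and (12), w.h.p. $\mathfrak u_j\le\Lambda^2$ and $|\mathfrak h_j-\tilde{\mathfrak h}_j|\le\delta$ on every $\mathcal N_j$. Suppose $\chi_j(y)\ne1$, and take $z\in\mathcal N_j$ within $r_j$ of $y$. Then $\beta_{U_j}(B(z,R^2r_j))>1-3\delta$. Lemma 5(c) forces $\mathfrak h_j(z)>(1-4\delta)S$, so $z\in\mathcal B_j$.

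By (8) and $r_j\ge\varepsilon$,
$$\frac1{g_j^*}\ge N\Big(\frac1K-\theta-o(1)\Big)+\frac{|\log r_j|}{2\pi^2}.$$
Since $S^2/2=16\pi^2/3$ and $1/g_j^*\le N$, (9) gives
$$\mathbb E|\mathcal B_j|\le r_j^{-4}\,r_j^{8/3}\exp\Big(-\frac{16\pi^2}3N\Big(\frac1K-\theta-12\delta\Big)\Big).$$
Markov's inequality proves (21). For the last claim, use $r_j^{-4/3}\le\exp\big(\frac{16\pi^2}3N(\frac\theta2+o(1))\big)$. ∎

Let $k_{(j)},Z_j,Q_j$ be the operators of step $j$. Given $\psi_J$, define downward
$$\psi_j=Q_jk_{(j)}Z_j\psi_{j+1},\qquad A_j(y)=r_j^{-2}\|\psi_j\|_{L^2(B(y,r_j))}.$$

**Lemma 8.** *W.h.p., $\sup_{j,y}A_j(y)\le e^{o(N)}\|\psi_J\|_2$ for every $\psi_J$.*

*Proof.* Fix $x\in\mathcal N_0$ and put $A_j^*=\sup_ye^{-|x-y|/(mr_j)}A_j(y)$. Lemma 3(b) gives
$$A_j(y)\le R^Ce^{|x-y|/(mr_{j+1})}A_{j+1}^* .$$
Thus $A_j^*\le R^CA_{j+1}^*$. Moreover, points with $|x-y|\ge m^2r_j$ contribute at most $A_{j+1}^*$ to $A_j^*$.

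Call $j$ *quiet* if the finite-range version of $|U_j|$ has $L^2$ norm at most $\lambda^{1/2}$ on the annulus $2m^5r_j\le|y-x|\le mr_{j+1}$. For different $j$ these events depend on $q$ in well-separated annuli, so they are independent. By (12), each fails with probability at most $e^{-N^{1/3}}$. The probability of more than $N^{3/4}$ failures is at most
$$(Je^{-N^{1/3}})^{N^{3/4}}\le e^{-N^{13/12}/2}.$$
So w.h.p. there are at most $N^{3/4}$ failures for every $x\in\mathcal N_0$.

For quiet $j$, work in $j$-units and write $\psi_j=\varphi-Q\Gamma\hat U\varphi$, where $\varphi=kZ\psi_{j+1}$. We have $|\varphi(y)|\le Ce^{|x-y|/(mR)}A_{j+1}^*$. Split $\hat U\varphi$ into its parts inside, on and outside the annulus. The first two have $L^{4/3}$ norms at most $m^CA_{j+1}^*$ and $R^C\lambda^{1/2}A_{j+1}^*$. The norm of $Q\Gamma:L^{4/3}\to L^4$ is unit-independent, and is bounded by Lemma 3(a). By Lemma 3(b), the third part contributes a negligible multiple of $A_{j+1}^*$ on $B(x,m^2+1)$. Hence $A_j^*\le m^CA_{j+1}^*$.

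The total growth factor is at most $m^{CJ}R^{CN^{3/4}}r_J^{-2}=e^{o(N)}$. ∎

Put $\ell_j=k_{(j)}Z_j^{-1}$, $L_j=\ell_0\cdots\ell_{j-1}$ and $w_j=(U_j-\hat U_j)\psi_j$. From $P\Gamma=1-k^2$ we get $(P+\hat U)Qk=k(P+U^\flat)$. Together with (3), this gives the exact identities
$$H_j\psi_j=\ell_jH_{j+1}\psi_{j+1}+w_j, \tag{22}$$
$$\ell_jU_j\psi_j=U_{j+1}\psi_{j+1}+(Z_j^{-2}-1)H_{j+1}\psi_{j+1}+\ell_jw_j. \tag{23}$$
By (11), products of consecutive $\ell_i$ have total variation at most $2$, and $\int e^{|x|/r_{j+1}}|L_j|(dx)\le C$.

Call an element of the real orthonormal Fourier basis a *low mode* if its frequency is at most $N^{1/1000}$. On low modes $L_J=1+o(1)$ uniformly.

By (7), the Hilbert–Schmidt norm of $U_J$ has root mean square at most $m^C\Lambda\lambda r_J^{-4}$. So $\|U_J\|\le\lambda^{9/10}$ w.h.p., and then $H_J\ge1/2$. For a low mode $f$, take $\psi_J=H_J^{-1}L_J^{-1}f$. By (22),
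$$H_0\psi_0=f+w,\qquad w=\sum_{j<J}L_jw_j. \tag{24}$$

To measure $w$, define
$$\Phi_j(x)=\sum_{z\in\mathcal B_j}e^{-|x-z|/r_{j+1}},\qquad\Phi=e^{-N}+\sum_{j<J}r_j^{-4/3}\Phi_j .$$
We have $\|\Phi_j\|_\infty\le CR^4$. Under (21), $\|\Phi_j\|_1\le CR^4r_j^{8/3}e^{-\alpha N}$, and hence
$$\|\Phi\|_2\le e^{-\alpha N/3}. \tag{25}$$

By Lemma 7, the kernel of $U_j-\hat U_j$ vanishes unless one of its arguments is within $r_j$ of $\mathcal B_j$. By Lemma 8, the root mean square of $w_j$ on $B(y,r_j)$ is therefore at most $e^{o(N)}r_j^{-2}\Phi_j(y)$. The same holds for $L_jw_j$. Thus
$$\int\frac{(L_jw_j)^2}{\Phi}\le e^{o(N)}r_j^{-8/3}\|\Phi_j\|_1\le e^{-\alpha N+o(N)}.$$
Lemma 8 also gives $\int\Phi\psi_0^2\le e^{o(N)}\|\Phi\|_1$. So w.h.p., for all low modes,
$$\|\Phi^{-1/2}w\|_2+\|\Phi^{1/2}\psi_0\|_2+\sum_j\|w_j\|_1\le e^{-\alpha N/3}. \tag{26}$$

Now (22) gives $\|H_j\psi_j\|_1\le C$. Summing (23) and using (11), we get $\|L_JU_0\psi_0-U_J\psi_J\|_1\le\lambda^{5/4}$.

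Let $f'$ be another low mode, and put $\varphi=GL_J^{-1}f$ and $\varphi'=GL_J^{-1}f'$. We have
$$\psi_0=G(f+w-U_0\psi_0),\qquad\|\psi_J-\varphi\|_2\le C\lambda^{9/10},\qquad\|M_J\|\le3R\lambda^2r_J^{-2}.$$
Therefore, w.h.p. and uniformly over low modes,
$$\langle f',\psi_0-Gf\rangle=-\langle\varphi',X_J\varphi\rangle+O(\lambda^{5/4}). \tag{27}$$

## 6. Proofs of the theorems

**The Gaussian limit.** The functions $\varphi,\varphi'$ are bounded in $C^1$, uniformly over low modes. For fixed $f,f'$ they converge to $Gf,Gf'$. By locality and (7),
$$\|\langle\varphi',X_J\varphi\rangle-\langle\varphi'\varphi,v_J\rangle\|_{L^2(\Omega)}\le m^C\Lambda\lambda r_J=o(\lambda).$$
Let $\phi$ be bounded in $C^1$. By (8) and the computation (20), $\lambda^{-1}\langle\phi,v_J\rangle$ has variance $\|\phi\|_2^2/(1-\theta)+o(1)$.

Up to a negligible error, this variable is a sum of $O(r_J^{-4})$ terms with a dependency graph of degree $m^C$. Each term has $L^p$ norm at most $C_pm^C\Lambda r_J^2$. For fixed $l\ge3$, the $l$-th cumulant is thus $O((m^C\Lambda)^lr_J^{2l-4})=o(1)$. Taking linear combinations, we conclude that jointly
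$$\lambda^{-1}\langle\varphi',X_J\varphi\rangle\Longrightarrow(1-\theta)^{-1/2}\int Gf\,Gf'\,dW. \tag{28}$$
The second moments on the left are bounded uniformly over low modes.

**The case $K\theta<2/3$.** W.h.p. nothing is erased. For $u\in H^1$, write $u=k(ku)+(1-k^2)u$. Formula (6), with $U_j$ in place of $V$, gives
$$\langle u,H_ju\rangle=\langle ku,Pku\rangle+\|(1-k^2)u\|_\Gamma^2+\langle u,U_ju\rangle\ge\langle ku,(P+U_j^\flat)ku\rangle .$$
If $ku=0$, the left side is at least $\delta\|u\|_\Gamma^2$ by Lemma 3(a). So $H_{j+1}>0$ implies $H_j>0$. Hence $H_\varepsilon>0$ w.h.p., which is the first part of Theorem 2.

In this case $w=0$ and $\psi_0=H_\varepsilon^{-1}f$. So (27) and (28) prove the joint convergence in Theorem 1.

**The case $a>0$, $K\theta<1$.** Let $\Psi=\rho_\varepsilon*\Phi$, where $\rho_\varepsilon=\varepsilon^{-4}\rho(\cdot/\varepsilon)$. Since $\log\Phi$ is $(R\varepsilon)^{-1}$-Lipschitz, $\Phi/2\le\Psi\le2\Phi$. Let $t$ be uniform on $[0,1]$ and independent of everything else. Set
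$$H^t=H_\varepsilon+t\Psi .$$

Condition on $(q_b,\tilde\xi,t)$, which fixes $t\Phi$. Adding $t\Psi$ amounts to shifting the white noise $\xi'$, rescaled to $\mathbb T$, by $tN\Phi/(a\lambda)$. By (25), this shift has $L^2$ norm $o(1)$ w.h.p. By the Cameron–Martin formula, the laws of $H^t$ and $H_\varepsilon$ are at total variation distance $o(1)$. It therefore suffices to treat $H^t$.

Now fix everything except $t$. The operator $B=\Psi^{-1/2}H_\varepsilon\Psi^{-1/2}$ is self-adjoint with discrete spectrum. So for almost every $t$,
$$(H^t)^{-1}=\Psi^{-1/2}(B+t)^{-1}\Psi^{-1/2}.$$
Boole's inequality gives, for any $F,F'\in L^2$,
$$\big|\{t:|\langle F',(H^t)^{-1}F\rangle|>y\}\big|\le Cy^{-1}\|\Psi^{-1/2}F\|_2\|\Psi^{-1/2}F'\|_2. \tag{29}$$

By (24), $H^t\psi_0=f+w^t$, where $w^t=w+t\Psi\psi_0$. Marking the objects built from $f'$ by primes, we obtain
$$\langle f',(H^t)^{-1}f\rangle=\langle f',\psi_0\rangle-\langle\psi_0',w^t\rangle+\langle (w^t)',(H^t)^{-1}w^t\rangle .$$
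By (26), the second term is $O(e^{-2\alpha N/3})$. Expand the third into four terms whose vectors do not depend on $t$. By (26) and (29), it is $O(e^{-\alpha N/3})$ outside a set of $t$ of measure $O(e^{-\alpha N/3})$. A union bound covers all pairs of low modes.

Thus (27) holds w.h.p. with $(H^t)^{-1}f$ in place of $\psi_0$. Now (28) proves the joint convergence.

**Convergence of the kernels for $a>0$.** The uniform error in (27) and the uniform second moments in (28) show that the low-mode part converges in law in $H^{-s_*}(\mathbb T\times\mathbb T)$ for $s_*>4$.

The zero mode of $\xi$ adds to $H_\varepsilon$ an independent Gaussian constant with standard deviation of order $\lambda$. For basis elements $f,f'$ of frequencies $p,p'$, Boole's inequality gives
$$\mathbb P(|\langle f',H_\varepsilon^{-1}f\rangle|>y)\le C/(\lambda y).$$
So w.h.p. all these coefficients are at most $N(1+|p|)^5(1+|p'|)^5$. For large $s_*$, the part with $\max(|p|,|p'|)>N^{1/1000}$ is therefore $o(\lambda)$ in $H^{-s_*}$. The same is true of $G$. This completes the proof of Theorem 1. ∎

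**Loss of positivity.** Let $q=\rho*\xi$ and $\theta>2/3$, so that $4\pi\sqrt\theta>S$. Since $S$ is the sharp constant, a sufficiently dilated near-optimizer $f\in C_c^\infty(\mathbb R^4)$ satisfies
$$\|\nabla f\|_2^2<4\pi\sqrt\theta\,\|\rho*f^2\|_2 .$$
In $0$-units, place $c\varepsilon^{-4}$ translates $f_z$ of $f$ far enough apart that the Gaussian variables $\lambda\langle q,f_z^2\rangle$ are independent. Their minimum converges in probability to
$$-\lim\lambda\sqrt{8|\log\varepsilon|}\,\|\rho*f^2\|_2=-4\pi\sqrt\theta\,\|\rho*f^2\|_2 .$$
Since $\varepsilon^2(1+c_\varepsilon)\to0$, w.h.p. some $f_z$ has Rayleigh quotient at most $-c$ in $0$-units. In the original units this is $-c\varepsilon^{-2}$, which completes the proof of Theorem 2. ∎
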